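# The sharp constant in Aubin's "hypothèse fondamentale", and symmetrization for the complex Monge–Ampère operator

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that Aubin's Moser–Trudinger inequality for Kähler potentials holds on every compact Kähler manifold with the constant $(n+1)^{-(n+1)}$ of the Euclidean ball, uniformly for all large exponents. This constant is optimal on every manifold, and a restriction on the exponent is necessary in general. We also obtain the critical exponential inequality and the volume–capacity inequality with the optimal exponent. The local ingredient is an exact symmetrization theorem for plurisubharmonic functions that needs no circular symmetry.

## 1. Introduction

Let $(X,\omega)$ be a compact connected Kähler manifold of dimension $n$. We use $dd^c=\frac{i}{2\pi}\partial\bar\partial$, so that $(dd^c\log|z|^2)^n=\delta_0$. Put
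$$\mu=\omega^n,\quad V=\mu(X),\quad \omega_\varphi=\omega+dd^c\varphi,\quad \bar\varphi=\frac1V\int_X\varphi\,d\mu,$$
$$I(\varphi)=\int_X\varphi\,(\omega^n-\omega_\varphi^n),\qquad E(\varphi)=\frac1{n+1}\sum_{j=0}^n\int_X\varphi\,\omega_\varphi^j\wedge\omega^{n-j}.$$
We write $x_\pm=\max(\pm x,0)$.

In 1984 Aubin [Au] proposed the *hypothèse fondamentale*: for all Kähler potentials $\varphi$,
$$\log\int_Xe^{-k(\varphi-\bar\varphi)}d\mu\le \xi\,k^{n+1}I(\varphi)+C.\tag{1.1}$$
He also raised the problem of the best constant $\xi$. As explained in [BB1, §6], he appears to have expected that on Fano manifolds it equals the best constant for the ball. The constant for the ball is now known to be
$$\xi_n=(n+1)^{-(n+1)}.$$

### Previous results

*Compact manifolds.* For $n=1$ the sharp inequalities are due to Moser [Mo] on the sphere and to Fontana [Fo] in general. For integral classes in any dimension, Berman and Berndtsson [BB1] proved
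$$\log\int_Xe^{-k\varphi}d\mu\le\frac{1+C/k}{n!}\,k^{n+1}(-E(\varphi))+C\qquad(\sup\varphi=0).\tag{1.2}$$
They also showed that Aubin's explicit conjecture for Fano manifolds is false, as Sano had noticed. Di Nezza, Guedj and Lu [DGL] proved an inequality of the type (1.2) for all Kähler classes, with a constant that depends on the manifold. To my knowledge, the optimal constant for large $k$ was not known for $n\ge2$, even asymptotically.

*Domains in $\mathbb C^n$.* Inequalities with an arbitrarily small loss in the constant were obtained in [ACKPZ, BB1, GKY]. A symmetrization theorem on the ball was proved for $S^1$-invariant functions in [BB2]. Recently Chen–Ma [CM] and Deng–Wang–Wang–Zhou [DWWZ] proved the sharp logarithmic Moser–Trudinger inequality on the ball. The paper [DWWZ] also proves the critical exponential inequality on strictly pseudoconvex domains, and the estimate
$$|K|\le e^{1+\frac12+\dots+\frac1n}\,|B_1|\exp\big(-n\operatorname{Cap}(K,B_1)^{-1/n}\big).\tag{1.3}$$
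Here $|\cdot|$ is Lebesgue measure and $B_R\subset\mathbb C^n$ is the ball of radius $R$ centred at $0$.

### New results

Let $\mathcal E^1(X,\omega)$ be the class of $\omega$-plurisubharmonic ($\omega$-psh) functions of finite energy. Let
$$\operatorname{Cap}_\omega(K)=\sup\Big\{\int_K\omega_u^n:\ u\ \ \omega\text{-psh},\ -1\le u\le0\Big\}.$$

**Theorem A.** *There is $C=C(X,\omega)$ such that the following hold for every nonconstant $\varphi\in\mathcal E^1(X,\omega)$.*

*(i) For every $k>0$,*
$$\log\int_Xe^{-k(\varphi-\bar\varphi)}d\mu\le\max\{\xi_nk^{n+1},C\}\,I(\varphi)+C.$$
*In particular, (1.1) holds with $\xi=\xi_n$ for all $k\ge k_0(X,\omega)$, with $C$ independent of $k$.*

*(ii)*
$$\int_X\exp\Big(n\,\frac{(\bar\varphi-\varphi)_+^{(n+1)/n}}{I(\varphi)^{1/n}}\Big)d\mu\le e^{C(1+I(\varphi))}.$$

*(iii) Every compact $K\subset X$ satisfies $\mu(K)\le C\exp\big(-n\operatorname{Cap}_\omega(K)^{-1/n}\big)$.*

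*The constants are optimal on every $(X,\omega)$. For each large $k$, (1.1) fails for every $\xi<\xi_n$, whatever $C$ is. The coefficient $n$ cannot be increased in (iii), nor in (ii), even under the restriction $I(\varphi)\le1$.*

So the constant of the ball is the right one for large $k$, on all compact Kähler manifolds. An example in §6 shows that neither the threshold $k_0$ nor the dependence on $I$ on the right of (ii) can be removed in general. We do not determine the least $k_0$.

If $\sup\varphi=0$, then $I(\varphi)+V|\bar\varphi|\le-(n+1)E(\varphi)$. Hence for large $k$, part (i) improves the coefficient $(1+C/k)/n!$ in (1.2) to $(n+1)^{-n}$.

For a nonpluripolar compact set $K\subset\mathbb C^n$, let $r(K)$ be the radius of the ball with the same Fekete–Leja transfinite diameter as $K$. We work with the equivalent definition (3.1).

**Theorem B.** *(i) Every nonpluripolar compact $K\subset\mathbb C^n$ satisfies $|K|\le|B_{r(K)}|$.*

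*(ii) Let $\Omega\subset\mathbb C^n$ be bounded and open, and let $R=r(\overline\Omega)$. Let $u\in C(\overline\Omega)$ be psh in $\Omega$, with $u=0$ on $\partial\Omega$ and $u\not\equiv0$. Put $M(s)=\int_{\{u<-s\}}(dd^cu)^n$. Then*
$$|\{u\le-t\}|\le|B_R|\exp\Big(-n\int_0^tM(s)^{-1/n}ds\Big),\qquad0<t<\|u\|_\infty.$$

For $n=1$, part (i) is Pólya's inequality between area and logarithmic capacity. Equality holds in (ii) for every radial $u$ on a ball.

**Corollary C.** *Let $\Omega$, $R$ and $u$ be as in Theorem B(ii).*

*(a) There is a radial psh function $u^\#\in C(\overline B_R)$, zero on $\partial B_R$, such that*
$$\int_{B_R}(-u^\#)(dd^cu^\#)^n=\int_\Omega(-u)(dd^cu)^n\quad\text{and}\quad\int_\Omega F(-u)\le\int_{B_R}F(-u^\#)$$
*for every continuous nondecreasing $F\ge0$.*

*(b) If $\Omega$ is hyperconvex and $K\subset\Omega$ is compact, then $|K|\le|B_R|\exp(-n\operatorname{Cap}(K,\Omega)^{-1/n})$.*

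*(c) If $(dd^cu)^n$ has Lebesgue density $f$, with decreasing rearrangement $f^*$, then*
$$\|u\|_\infty\le\frac1n\int_0^{|B_R|}\Big(\int_0^vf^*\Big)^{1/n}\frac{dv}v.$$

Part (a) is a Pólya–Szegő principle. It reduces all best Sobolev constants for the Monge–Ampère energy on the ball to the radial case. With $F(x)=x^{n+1}$ it is a Faber–Krahn inequality among domains of given transfinite diameter. Part (b) replaces the factor $e^{1+\dots+1/n}$ in (1.3) by $1$, and is an equality for concentric balls. Part (c) is an equality for radially decreasing $f$ on a ball.

### Method

We adapt the scheme that Morpurgo and Qin [MQ] (see also [MNQ]) use for Riemannian Sobolev and Moser–Trudinger inequalities:

1. Prove a sharp local inequality (§3).
2. Extend it to all sets of small volume, using that nearly extremal sets have small diameter (§4).
3. Rearrange. The errors are summable, so Moser's one-dimensional lemma applies at the critical constant (§5).
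4. Truncate at a level set of fixed small volume, and pay for the truncation height with the unused energy (§6).

The Monge–Ampère energy is not governed by perimeter, so we use the energy of psh envelopes in its place. Envelopes of nonconvex functions of a potential appear in [DGL], and subextension to $\mathbb C^n$ appears in [CKZ]. The link between the ball and $\mathbb P^n$ is from [BB1]. The use of "concave and bounded, hence monotone" follows [BL]. On the ball, [DWWZ] also combines a comparison of sublevel sets with Moser's lemma.

## 2. Tools

Constants $C$ depend only on $(X,\omega)$ and may change from line to line. Facts (F1)–(F4) are standard; see [GZ2, BBo].

**(F1)** For bounded $\omega$-psh $u,v$,
$$E(u)-E(v)=\frac1{n+1}\sum_{j=0}^n\int(u-v)\,\omega_u^j\wedge\omega_v^{n-j}\le\int(u-v)\,\omega_v^n.\tag{2.1}$$
The derivative of $E$ at $u$ is $\omega_u^n$. The functional $E$ is continuous under uniform limits and under bounded monotone limits.

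**(F2)** Let $u,v$ be bounded $\omega$-psh functions on an open set $U$. If they agree outside a compact subset of $U$, then $\omega_u^j\wedge\omega^{n-j}$ and $\omega_v^j\wedge\omega^{n-j}$ have the same mass on $U$. If $u\le v$, then
$$\mathbf 1_{\{u=v\}}\,\omega_u^n\le\mathbf 1_{\{u=v\}}\,\omega_v^n,$$
by Demailly's inequality for $\max(u,v)$. The same statements hold for psh functions.

**(F3)** For $K\subset X$ compact and nonpluripolar, and $f\in C(K)$, let
$$P_Kf=\big(\sup\{u\ \ \omega\text{-psh}:u\le f\text{ on }K\}\big)^*.$$
This function is bounded and $\omega$-psh. We have $P_Kf\le f$ on $K$ outside a pluripolar set, and everywhere in the interior of $K$. The measure $\omega_{P_Kf}^n$ is carried by $K\cap\{P_Kf=f\}$. The map $P_K$ is 1-Lipschitz for the sup norm, and $P_Xf$ is continuous.

**(F4)** Every $\omega$-psh $u$ satisfies $\int(\sup u-u)\,d\mu\le C$. Every $\varphi\in\mathcal E^1$ is a decreasing limit of smooth Kähler potentials $\varphi_j$, and then $I(\varphi_j)\to I(\varphi)$.

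On $(\mathbb P^n,\omega_{FS})$, where $V=1$, we identify a bounded $\omega_{FS}$-psh function $u$ with the psh function $\psi=u+\log(1+|z|^2)$ on $\mathbb C^n$. Energies, obstacles and envelopes are read through this identification. Integrals over subsets of $\mathbb C^n$ with no measure indicated are Lebesgue integrals.

**(F5)** (Ding–Tian [DT].) For every such $\psi$,
$$\int_{\mathbb C^n}e^{-(n+1)\psi}\le|B_1|\,e^{-(n+1)E(\psi)}.$$

**(F6)** (Berndtsson [Be], applied to $-K_{\mathbb P^n}$.) Let $W\subset\mathbb C$ be open, and let $\Psi(\zeta,z)$ be psh on $W\times\mathbb C^n$ with $\Psi-\log(1+|z|^2)$ bounded. Then $\zeta\mapsto-\log\int_{\mathbb C^n}e^{-(n+1)\Psi(\zeta,\cdot)}$ is subharmonic.

**(F7)** (Moser [Mo], after rescaling.) If $y\ge0$ is locally absolutely continuous on $[0,\infty)$, $y(0)=0$, and $0<Y=\int_0^\infty|y'|^{n+1}dx<\infty$, then
$$\int_0^\infty\exp\big(n\,y(x)^{(n+1)/n}Y^{-1/n}-nx\big)dx\le C_n.$$

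**Lemma 2.1.** *Let $K$ be as in (F3) and $f,g\in C(K)$. Suppose that $-h\le g\le0$ and that $g=0$ outside a Borel set $U\subset K$. Put $\psi_\tau=P_K(f+\tau g)$. If $\omega_{\psi_\tau}^n(U)\le q(\tau)$ for $0<\tau\le p$, with $q$ Riemann integrable, then*
$$E(\psi_0)-E(\psi_p)\le h\int_0^pq(\tau)\,d\tau.$$

*Proof.* Let $0\le\sigma<\tau\le p$. By (F3), $\psi_\sigma-\psi_\tau\le(\tau-\sigma)(-g)$ almost everywhere for $\omega_{\psi_\tau}^n$. So (2.1) gives $E(\psi_\sigma)-E(\psi_\tau)\le(\tau-\sigma)\,h\,q(\tau)$. Sum over finer and finer partitions of $[0,p]$. ∎

## 3. Symmetrization in $\mathbb C^n$

For a nonpluripolar compact $K\subset\mathbb C^n$, let $H_K=P_K0$ be its Siciak extremal function, which grows like $\log|z|^2$. Define $r(K)$ by
$$\log r(K)^2=-\frac{n+1}n\big(E(H_K)-E(H_{\overline B_1})\big).\tag{3.1}$$
Then $r$ increases with $K$.

We have $H_{\overline B_R}=(\log(|z|^2/R^2))_+$. For $R>R'$ and $s=\log(R/R')^2$, formula (2.1) applied to $H_{\overline B_R}+s=\max(H_{\overline B_{R'}},s)$ gives
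$$E(H_{\overline B_R})+s-E(H_{\overline B_{R'}})=\frac s{n+1}.$$
Hence $r(\overline B_R)=R$. By [Ru, BBo], $r$ is a constant multiple of the transfinite diameter. The proofs do not use this identification.

### Proof of Theorem B(i)

The closed $\varepsilon$-neighbourhoods of $K$ have continuous extremal functions, which increase almost everywhere to $H_K$ as $\varepsilon\downarrow0$ [Kl, §5.1]. So we may assume that $H=H_K$ is continuous and vanishes on $K$.

*Step 1: $|\{H\le s\}|\ge e^{ns}|K|$ for $s\ge0$.*

Apply (F6) to $\Psi(\zeta,z)=(H(e^{\zeta/2}z)-\operatorname{Re}\zeta)_+$ on $\{\operatorname{Re}\zeta>-1\}\times\mathbb C^n$. With $s=\operatorname{Re}\zeta$,
$$L(s):=\int e^{-(n+1)\Psi(\zeta,\cdot)}=e^{-ns}\int e^{-(n+1)(H-s)_+}.$$
Thus $\log L$ is concave and bounded on $(-1,\infty)$, and hence nondecreasing. Differentiating from the right under the integral sign gives $L'_+=L-(n+1)e^{-ns}|\{H\le s\}|$. Therefore
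$$(n+1)e^{-ns}|\{H\le s\}|=L(s)\big(1-(\log L)'_+(s)\big).$$
Both factors on the right are nonnegative and nondecreasing. Comparing with $s=0$ proves the claim.

*Step 2: if $f$ is smooth, convex and increasing on $[0,\infty)$, and $f(x)-x$ is bounded, then $E(f(H))-E(H)$ does not depend on $K$.*

The measure $(dd^cH)^n$ is a probability measure carried by $\{H=0\}$. Let $g$ be convex, increasing, and affine near a point $x>0$. By (F2), $(dd^cg(H))^n$ has mass $g'(x)^n$ on $\{H<x\}$. By uniform approximation with piecewise affine functions, the push-forward of $(dd^cg(H))^n$ under $H$ is therefore independent of $K$ for every convex increasing $g$. The claim follows from
$$E(f(H))-E(H)=\int_0^1\!\!\int(f(H)-H)\,\big(dd^c[(1-\theta)H+\theta f(H)]\big)^n\,d\theta.$$

*Step 3.* Take $f(x)=\log(e^s+e^x)$. Then
$$E(f(H_{\overline B_1}))\ge E(\log(e^s+|z|^2))=\frac s{n+1}.$$
The equality holds because the middle term vanishes at $s=0$, and its $s$-derivative is the mean of $|Z_0|^2/|Z|^2$ over $\mathbb P^n$. By Step 2, (3.1) and (F5),
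$$\int(e^s+e^H)^{-n-1}\le|B_1|\,r(K)^{2n}e^{-s}.$$
Step 1 says that $|\{H\le x\}|\ge\frac{|K|}{|B_1|}|\{H_{\overline B_1}\le x\}|$ for all $x\ge0$. Hence
$$\int(e^s+e^H)^{-n-1}\ge\frac{|K|}{|B_1|}\int(e^s+1+|z|^2)^{-n-1}=\frac{|K|}{e^s+1}.$$
Let $s\to\infty$. ∎

### Proof of Theorem B(ii)

Put $K_s=\{u\le-s\}$, and fix $0<s<s+h<\|u\|_\infty$. Let
$$U=\{u<-s\},\qquad g=\max(u+s,-h),\qquad\psi_\tau=P_{K_s}(\tau g).$$
The obstacle $\tau g$ is psh on $U$. By (F3) and (F2),
$$\int_U(dd^c\psi_\tau)^n\le\tau^n\int_U(dd^cg)^n=\tau^nM(s).$$
For $p>0$ we have $\psi_p\le-ph$ on $K_{s+h}$, so $\psi_p+ph\le H_{K_{s+h}}$. Lemma 2.1 now gives
$$E(H_{K_{s+h}})-E(H_{K_s})\ge h\Big(p-\frac{p^{n+1}}{n+1}M(s)\Big)\qquad\text{for all }p>0.$$
In particular $M(s)>0$. Choosing $p=M(s)^{-1/n}$, we get
$$\log r(K_{s+h})^2\le\log r(K_s)^2-hM(s)^{-1/n}.$$
The function $M$ is monotone, and $r(K_s)\le R$. Summing over fine partitions of $[s,t]$ and letting $s\to0$ gives
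$$r(K_t)^2\le R^2\exp\Big(-\int_0^tM^{-1/n}ds\Big).$$
Now apply part (i) to $K_t$. ∎

### Proof of Corollary C

Let $t_*=\|u\|_\infty$ and $S(t)=\int_0^tM^{-1/n}ds$. The function $S$ is convex and strictly increasing on $[0,t_*)$. Its inverse $y$, extended by the value $t_*$, is concave and nondecreasing.

(a) The function $u^\#(z)=-y(\log(R^2/|z|^2))$ is psh. For $0<t<t_*$, the set $\{u^\#<-t\}$ has volume $|B_R|e^{-nS(t)}$ and Monge–Ampère mass $y'_+(S(t))^n=M(t)$. So both energies equal $\int_0^{t_*}M\,ds$. The inequality follows from Theorem B, which also gives $|\Omega|\le|B_R|$.

(b) Let $K'\subset\Omega$ be the closed $\varepsilon$-neighbourhood of $K$. Its relative extremal function is continuous, equals $-1$ on $K$, and has total mass $\operatorname{Cap}(K',\Omega)$ [Kl, §§4.5–4.7]. Apply Theorem B(ii), let $t\to1$, and then let $\varepsilon\to0$.

(c) Put $F(v)=\int_0^vf^*$. By Theorem B(ii), $M(t)\le F(|B_R|e^{-nS(t)})$. Hence
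$$t_*=\int_0^{t_*}M^{1/n}\,dS\le\int_0^\infty F(|B_R|e^{-nx})^{1/n}dx.$$
Substitute $v=|B_R|e^{-nx}$. ∎

## 4. Sets of small volume in a Kähler manifold

Write $d$ for the Riemannian distance and $D(a,r)$ for geodesic balls. Using a finite atlas and cut-off functions, fix $r_0>0$, $\Lambda\ge1$, and the following data for each $a\in X$, with bounds independent of $a$:

- bi-Lipschitz holomorphic coordinates centred at $a$, defined near $\overline{D(a,r_0)}$;
- a function $\rho_a\in C^\infty(X)$ with $0\le\rho_a\le C$, $dd^c\rho_a\ge-C\omega$, and $dd^c\rho_a=\omega$ on $D(a,r_0)$;
- a function $\ell_a\le0$, smooth away from $a$ and compactly supported in $D(a,r_0)$, with $dd^c\ell_a\ge-\Lambda\omega$ and $|\ell_a-\log d(a,\cdot)^2|\le C$.

**Lemma 4.1.** *Let $D\subset D(a,r_0)$ be open, and let $\psi\le0$ be continuous and $\omega$-psh on $X$. Let $\sigma\ge0$ and $\tau,T\in\mathbb R$. Suppose that $\psi\ge-\sigma$ on $\partial D$ and that $\mu(D\cap\{\psi\le-\tau\})\ge Ve^{-nT}$. Then for $0\le\theta\le1$,*
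$$\int_D(-\psi)\,\omega_\psi^n\ge(n+1)\theta^n(\tau-\sigma)-n\theta^{n+1}T-C.$$

*Proof.* The hypothesis forces $T\ge0$. Put $t=\tau-\sigma-\sup\rho_a-1$. If $t\le0$, the claim is trivial.

Otherwise, consider $u=\psi+\rho_a+\sigma$. It is psh on $D$ and vanishes on the boundary of $\Omega=D\cap\{u<0\}$. Also $u\le-t-1$ on $D\cap\{\psi\le-\tau\}$. Theorem B(ii), applied in the chart, gives $\int_0^tM^{-1/n}ds\le T+C$.

By the arithmetic–geometric mean inequality, $M\ge(n+1)\theta^n-n\theta^{n+1}M^{-1/n}$. Integrate this over $[0,t]$, and use
$$\int_0^tM\,ds\le\int_\Omega(-u)(dd^cu)^n\le\int_D(-\psi)\,\omega_\psi^n.\qquad∎$$

For bounded $\omega$-psh $w$, define the lower-order energy
$$G(w)=\sum_{j=0}^{n-1}\int_X(-w)\,\omega_w^j\wedge\omega^{n-j}.$$
Its derivative is $-n\,\omega_w^{n-1}\wedge\omega$. Like $-E$, it is nonincreasing and convex. Moreover $G(0)=0$, and $G(w-b)=G(w)+nVb$ for constants $b$. If $w\le0$, then
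$$-(n+1)E(w)=\int(-w)\,\omega_w^n+G(w)\ge G(w)\ge0.\tag{4.1}$$

The next proposition replaces the small-volume isoperimetric inequality of [MQ]. Its leading terms are exactly the Euclidean ones. The gain $cG(w)$ will cancel an error term in §5.

**Proposition 4.2.** *There are $\varepsilon,c\in(0,1)$, depending only on $(X,\omega)$, with the following property. If $w\le0$ is continuous and $\omega$-psh, $\tau>0$, and $\mu(\{w\le-\tau\})\ge Ve^{-nT}$, then*
$$-(n+1)E(w)\ge(n+1)\varepsilon^n\tau-n\varepsilon^{n+1}T+c\,G(w)-C.$$

*Proof.* Put $\alpha=1/(12n+8)$ and $\kappa=\alpha^2/(2\Lambda)$. First assume that $T>0$ and $\theta:=\tau/T\le\kappa$. We claim that
$$-(n+1)E(w)\ge\theta^{n+1}T+c\,G(w)-C.\tag{4.2}$$
For bounded $T$ this follows from (4.1). So we may assume that the radii
$$\varrho=e^{-\alpha T/2},\qquad\delta=e^{-\alpha^2T/2}$$
satisfy $\varrho<\delta/2$ and $2\delta<r_0$.

Let $K=\{w\le-\tau\}$. Cover $X$ by $Q\le Ce^{n\alpha T}$ balls of radius $\varrho$. Call one of these balls *heavy* if it meets $K$ in a set of measure at least $\mu(K)/(2Q)$. The heavy balls together contain at least half of the measure of $K$. Fix the centre $a$ of a heavy ball.

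*Case 1: some heavy ball has a centre $a'$ with $d(a,a')>\delta$.*

The function
$$\psi=\max\Big(w,\frac\theta\alpha(\ell_a+\ell_{a'})\Big)$$
is continuous and $\omega$-psh, and $w\le\psi\le0$. On the boundary of $D=D(a,\delta/2)$ we have $\ell_a,\ell_{a'}\ge-\alpha^2T-C$, so $\psi\ge-2\alpha\tau-C$ there. On $K\cap D(a,\varrho)$ we have $\psi\le-\tau+C$, and this set has measure at least $C^{-1}e^{-n(1+\alpha)T}$. Lemma 4.1 gives
$$\int_D(-\psi)\,\omega_\psi^n\ge\big[(n+1)(1-2\alpha)-n(1+\alpha)\big]\theta^{n+1}T-C=\tfrac34\theta^{n+1}T-C.$$
The same bound holds on the disjoint ball $D(a',\delta/2)$. Hence
$$-(n+1)E(w)\ge-(n+1)E(\psi)\ge\tfrac32\theta^{n+1}T-C.$$
Adding $\frac23$ of this inequality to $\frac13$ of (4.1) gives (4.2) for every $c\le\frac13$.

*Case 2: all heavy balls have centres within distance $\delta$ of $a$.*

Then $\mu(K\cap D(a,2\delta))\ge\frac12Ve^{-nT}$. Put $\psi=\max(w,\ell_a/\Lambda)$ and $D=D(a,r_0)$. The function $\psi$ vanishes near $X\setminus D$. On $K\cap D(a,2\delta)$ we have $\psi\le-\tau+C$, because $\alpha^2T/\Lambda\ge\tau$. Lemma 4.1 with $\sigma=0$ gives
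$$-(n+1)E(\psi)\ge\theta^{n+1}T-C.\tag{4.3}$$

Let $\Theta=\sum_{j=0}^{n-1}\omega_w^j\wedge\omega^{n-1-j}$. Since $\psi\ge w$, and $\psi=0$ near $X\setminus D$, formula (2.1) gives
$$(n+1)(E(\psi)-E(w))\ge\int_{X\setminus D}(-w)\,\omega\wedge\Theta.\tag{4.4}$$
The form $\omega-dd^c\rho_a$ vanishes on $D$ and is at most $C\omega$. Integrating by parts,
$$
\begin{aligned}
G(w)&=\int(-w)(\omega-dd^c\rho_a)\wedge\Theta+\int\rho_a(\omega-\omega_w)\wedge\Theta\\
&\le C\int_{X\setminus D}(-w)\,\omega\wedge\Theta+C.
\end{aligned}
$$
Together with (4.3) and (4.4), this proves (4.2) for small $c>0$.

*The general case.* Define $\varepsilon$ by $(n+1)\varepsilon^n=\kappa^n$. If $\tau\le\kappa T$, use (4.2) and the inequality $\theta^{n+1}\ge(n+1)\varepsilon^n\theta-n\varepsilon^{n+1}$. If $\tau>\kappa T$, the volume hypothesis also holds with $\tau/\kappa$ in place of $T$. Then (4.2) applies with $\theta=\kappa$, and its main term is $\kappa^n\tau=(n+1)\varepsilon^n\tau$. Since $T\ge0$, this suffices. ∎

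## 5. The distribution function of a Kähler potential

In this section $\varphi$ is a smooth Morse function with $\omega_\varphi>0$. For $s\in\mathbb R$, put
$$U_s=\{\varphi<-s\},\qquad m_j(s)=\int_{U_s}\omega_\varphi^j\wedge\omega^{n-j},\qquad N=m_n-m_0.$$
Level sets of $\varphi$ have measure zero, so these functions are continuous. At regular values, Stokes' theorem gives
$$m_{j+1}(s)-m_j(s)=\int_{\partial U_s}d^c\varphi\wedge\omega_\varphi^j\wedge\omega^{n-1-j}\ge0.\tag{5.1}$$
Thus $m_0\le m_1\le\dots\le m_n$ everywhere.

Every level strictly between $\min\varphi$ and $\max\varphi$ contains a regular point, because a finite set cannot disconnect $X$. A neighbourhood of that point gives a positive lower bound in (5.1) for all nearby regular levels. Hence $N(s)>0$ when $\min\varphi<-s<\max\varphi$. By Fubini's theorem,
$$I(\varphi)=\int_{\mathbb R}N(s)\,ds.$$

With $\varepsilon$ and $c$ from Proposition 4.2, fix
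$$A=\frac{n+1}c,\qquad\eta=\Big(\frac\varepsilon A\Big)^n,\qquad v_0=\min\Big(\frac V2,\frac{\varepsilon^n}4\Big).$$
Add a constant to $\varphi$ so that $m_0(0)=v_0$. Then $t_*:=-\min\varphi>0$. By (F4),
$$0<b:=\max\varphi\le C.$$
Split the energy as $I(\varphi)=I_1+I_2+I_3$, where
$$I_1=\int_{-\infty}^0N\,ds,\qquad I_2=\int_0^{t_*}\min(N,\eta)\,ds,\qquad I_3=\int_0^{t_*}(N-\eta)_+\,ds.$$
Finally, put
$$S(t)=\int_0^t\min(N,\eta)^{-1/n}ds,\qquad0\le t<t_*.$$

**Proposition 5.1.** *For $0\le t<t_*$,*
$$m_0(t)\le\exp\big(C(1+I_3)-nS(t)\big).$$

*Proof.* Fix $t\in(0,t_*)$. Put
$$p=\varepsilon S',\qquad v=-\varepsilon S(\min(\varphi_-,t)),\qquad w=P_Xv.$$
The function $p$ is continuous on $[0,t]$, and $p\ge A>1$.

*Step 1: an upper bound for the energy of $w$.* We show that
$$-(n+1)E(w)\le\int_0^t\big(p^{n+1}N+(n+1)p\,m_0+(n+1)m_{n-1}\big)ds.\tag{5.2}$$

Take a uniform partition $s_i=ih$, $0\le i\le l$, of $[0,t]$. Put
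$$g_i=\max\big(\min(\varphi+s_i,0),-h\big),\qquad f_i=\sum_{j<i}p(s_j)g_j.$$
Outside $U_{s_i}$ we have $g_i=0$. On $U_{s_i}$, the function $f_i$ is constant and $g_i=\max(\varphi+s_i,-h)$ is $\omega$-psh. Fix $i<l$, and let $\nu_\tau$ be the Monge–Ampère measure of $\psi_\tau=P_X(f_i+\tau g_i)$.

If $\tau\le1$, the obstacle is $\omega$-psh on $U_{s_i}$. By (F3), (F2) and the ordering of the $m_j$,
$$
\begin{aligned}
\nu_\tau(U_{s_i})&\le\int_{U_{s_i}}\big((1-\tau)\omega+\tau\omega_\varphi\big)^n\\
&\le\tau^nm_n(s_i)+(1-\tau^n)m_{n-1}(s_i)\le\tau^nN(s_i)+m_{n-1}(s_i).
\end{aligned}
$$

If $\tau>1$, both $\psi_\tau$ and the obstacle are $\tau\omega$-psh on $U_{s_i}$, and $\nu_\tau\le(\tau\omega+dd^c\psi_\tau)^n$. Since $\nu_\tau$ is carried by the contact set, (F2) gives $\nu_\tau\le\tau^n\omega_{g_i}^n$ on $U_{s_i}$. On $U_{s_{i+1}}$ the obstacle is constant, so there we have the better bound $\nu_\tau\le\omega^n$. The mass of $\omega_{g_i}^n$ on $U_{s_i}\setminus U_{s_{i+1}}$ is
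$$N_i:=m_n(s_i)-m_0(s_{i+1})\ge N(s_i).$$

In both cases, therefore,
$$\nu_\tau(U_{s_i})\le\tau^nN_i+m_0(s_i)+\mathbf 1_{\{\tau\le1\}}\,m_{n-1}(s_i).$$
Apply Lemma 2.1 and sum over $i$:
$$-E(P_Xf_l)\le h\sum_{i<l}\Big(\frac{p(s_i)^{n+1}}{n+1}N_i+p(s_i)m_0(s_i)+m_{n-1}(s_i)\Big).$$
As $h\to0$, $f_l\to v$ uniformly. This gives (5.2).

*Step 2: the term $m_{n-1}$.* Let $\varphi_t=\max(\varphi,-t)$. By (F2) and Fubini's theorem,
$$\int_0^tm_{n-1}\,ds=\int_X(\varphi_t)_-\;\omega_{\varphi_t}^{n-1}\wedge\omega\le G(\varphi_t-b)=G(\varphi_t)+nVb.$$
Since $p\ge A$, we have $w\le v\le A\varphi_t$. Monotonicity and convexity of $G$ give $G(\varphi_t)\le G(w/A)\le G(w)/A$. By the choice of $A$,
$$(n+1)\int_0^tm_{n-1}\,ds\le c\,G(w)+C.\tag{5.3}$$

*Step 3: comparison with Proposition 4.2.* Define $T(t)$ by $m_0(t)=Ve^{-nT(t)}$. On $U_t$ we have $w\le-\varepsilon S(t)$. Apply Proposition 4.2 with $\tau=\varepsilon S(t)$, and combine it with (5.2) and (5.3). The terms $cG(w)$ cancel, leaving
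$$(n+1)\varepsilon^{n+1}S(t)-n\varepsilon^{n+1}T(t)\le\int_0^t\big(p^{n+1}N+(n+1)p\,m_0\big)ds+C.$$
Since $p=A$ wherever $N>\eta$,
$$p^{n+1}N=\varepsilon^{n+1}S'+A^{n+1}(N-\eta)_+.$$
Hence, with $J=C(1+I_3)$, we have for all $t\in(0,t_*)$
$$T(t)\ge\int_0^t\big(1-2\varepsilon^{-n}m_0(s)\big)S'(s)\,ds-J.\tag{5.4}$$

*Step 4: the volume error is summable.* For $s\ge0$ we have $2\varepsilon^{-n}m_0(s)\le2\varepsilon^{-n}v_0\le\frac12$. So (5.4) first gives $T\ge S/2-J$. It follows that
$$\int_0^tm_0S'\,ds\le V\int_0^\infty\min\big(1,e^{n(J-x/2)}\big)dx=V\Big(2J+\frac2n\Big).$$
Substituting this back into (5.4) gives $T(t)\ge S(t)-C(1+I_3)$. ∎

## 6. Proof of Theorem A

### Parts (i) and (ii)

By (F4), the density of Morse functions and Fatou's lemma, it suffices to treat smooth Morse Kähler potentials. Both statements are invariant under adding a constant, so we keep the normalization and notation of §5.

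*The part of small volume.* Let $y$ be the inverse of $S$, extended by the value $t_*$. It is Lipschitz, and
$$\int_0^\infty(y')^{n+1}dx=\int_0^{t_*}(S')^{-n}dt=I_2.$$
By Proposition 5.1, $m_0(y(x))\le\Gamma e^{-nx}$ for all $x\ge0$, where $\Gamma=e^{C(1+I_3)}$. We may assume $\Gamma\ge V$. For any nondecreasing $C^1$ function $F\ge0$,
$$\int_XF(\varphi_-)\,d\mu=VF(0)+\int_0^\infty(F\circ y)'(x)\,m_0(y(x))\,dx\le n\Gamma\int_0^\infty F(y(x))e^{-nx}dx.$$
Moser's lemma (F7) now gives
$$\int_X\exp\big(n\,\varphi_-^{(n+1)/n}I_2^{-1/n}\big)d\mu\le e^{C(1+I_3)}.\tag{6.1}$$

*The truncation height.* Let $\beta$ be the mean of $\varphi_+$, so that $\bar\varphi\le\beta\le b\le C$. The function $\varphi_+$ vanishes on a set of measure $v_0$. By the Poincaré inequality, the coarea formula and (5.1),
$$v_0\beta^2\le\int(\varphi_+-\beta)^2d\mu\le C\int_{\{\varphi>0\}}d\varphi\wedge d^c\varphi\wedge\omega^{n-1}=C\int_{-\infty}^0(m_1-m_0)\,ds\le CI_1.$$
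Since $\beta\le C$, it follows that $\beta^{n+1}\le CI_1$.

We have $(\bar\varphi-\varphi)_+\le\beta+\varphi_-$. By Hölder's inequality,
$$\frac{(\beta+\varphi_-)^{(n+1)/n}}{(I_1+I_2)^{1/n}}\le\frac{\beta^{(n+1)/n}}{I_1^{1/n}}+\frac{\varphi_-^{(n+1)/n}}{I_2^{1/n}}\le C+\frac{\varphi_-^{(n+1)/n}}{I_2^{1/n}}.$$
Together with (6.1), this gives
$$\int_X\exp\Big(n\,\frac{(\bar\varphi-\varphi)_+^{(n+1)/n}}{(I_1+I_2)^{1/n}}\Big)d\mu\le e^{C(1+I_3)}.\tag{6.2}$$
Since $I_1+I_2\le I(\varphi)$ and $I_3\le I(\varphi)$, this proves (ii).

Young's inequality gives
$$kx\le\xi_nk^{n+1}Y+n\,x_+^{(n+1)/n}Y^{-1/n}\qquad(x\in\mathbb R,\ Y>0).$$
Apply it with $x=\bar\varphi-\varphi$ and $Y=I_1+I_2$. By (6.2),
$$\log\int_Xe^{-k(\varphi-\bar\varphi)}d\mu\le\xi_nk^{n+1}(I_1+I_2)+CI_3+C.$$
This proves (i). ∎

### Part (iii)

Write $\gamma=\operatorname{Cap}_\omega(K)$. We may assume that $\mu(K)>0$ and $(n+1)\gamma\le V$, since otherwise the claim is trivial. Let
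$$h_K=\big(\sup\{u\ \ \omega\text{-psh}:u\le0,\ u\le-1\text{ on }K\}\big)^*.$$
By [GZ1, §4], $-1\le h_K\le0$, $h_K=-1$ almost everywhere on $K$, and $\gamma=\int(-h_K)\,\omega_{h_K}^n$. In particular $h_K$ is not constant. Put $x=-\overline{h_K}\in(0,1)$. Then
$$I(h_K)=\gamma-Vx\le\gamma\,(1-(n+1)x)\le\gamma\,(1-x)^{n+1}.$$
Almost everywhere on $K$ we have $\overline{h_K}-h_K=1-x$. So (ii) gives $\mu(K)\exp(n\gamma^{-1/n})\le e^{C(1+V)}$. ∎

### Optimality

Fix holomorphic coordinates $z$ centred at a point of $X$. Let $\ell(\zeta)=\chi(\zeta)\log|\zeta|^2$, where $\chi\in C_c^\infty(B_1)$, $0\le\chi\le1$, and $\chi=1$ on $B_{1/2}$. There are constants $\Lambda',\lambda_0>0$ such that
$$\varphi=\lambda\max\big(\ell(\zeta),-T\big),\qquad\zeta=z/\sqrt{\Lambda'\lambda},$$
extended by zero, is $\omega$-psh for all $0<\lambda\le\lambda_0$ and $T\ge2$.

By integration by parts, $I(\varphi)$ and $-(n+1)E(\varphi)$ are linear combinations of $\int\varphi\,d\mu=O(\lambda^{n+1})$ and of the terms
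$$\int d\varphi\wedge d^c\varphi\wedge(dd^c\varphi)^j\wedge\omega^{n-1-j},\qquad0\le j\le n-1.$$
The term $j=n-1$ has coefficient one in both, and equals $\lambda^{n+1}(T+O(1))$. In the coordinate $\zeta$ we have $\omega=O(\lambda)$. So the other terms have densities $O(\lambda^{n+1}|\zeta|^{2-2n})$, and contribute $O(\lambda^{n+1})$.

Put $K=\{\varphi=-\lambda T\}$. Uniformly in $\lambda$ and $T$,
$$I(\varphi)=\lambda^{n+1}(T+O(1)),\qquad-(n+1)E(\varphi)=\lambda^{n+1}(T+O(1)),\qquad\mu(K)\asymp\lambda^ne^{-nT}.$$

For (i), fix $k\ge(n+1)/\lambda_0$ and take $\lambda=(n+1)/k$. As $T\to\infty$, the left side of (1.1) is at least $T-O(1)$, while $k^{n+1}I(\varphi)=T/\xi_n+O(1)$. Hence $\xi\ge\xi_n$.

For (ii) and (iii), take $\lambda=1/T$. Then $\log\mu(K)=-(n+o(1))T$ and $I(\varphi)=(1+o(1))T^{-n}\to0$. On $K$,
$$(\bar\varphi-\varphi)^{(n+1)/n}I(\varphi)^{-1/n}=(1+o(1))T.$$
Also $\varphi\le h_K$, so
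$$\operatorname{Cap}_\omega(K)\le-(n+1)E(h_K)\le-(n+1)E(\varphi)=(1+o(1))T^{-n}.$$
Hence the coefficient $n$ cannot be increased in either statement. ∎

### The restrictions in (i) and (ii) are necessary

Take $X=\mathbb P^1\times\mathbb P^1$ with $\omega=\omega_{FS}\oplus a\,\omega_{FS}$, where $0<a<2$. Let
$$\varphi=\max\Big(\log\frac{|z_1|^2}{1+|z_1|^2},-T\Big).$$
Then $I(\varphi)=2aT+O(1)$ and $\bar\varphi=O(1)$. Moreover $\varphi=-T$ on a set of measure comparable to $e^{-T}$.

Letting $T\to\infty$, we see that (1.1) with $\xi=\xi_2=1/27$ fails whenever $k-1>2ak^3/27$. For any given $k>1$ this happens when $a$ is small, so $k_0$ must depend on $(X,\omega)$.

The integral in (ii) is at least $\exp\big((\sqrt{2/a}-1-o(1))T\big)$. So in general the right side of (ii) must grow exponentially in $I(\varphi)$.
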